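# Moments of moments of the Riemann zeta function for all real exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $k$-th moment of $\int|\zeta(\frac12+it+ih)|^b\,d\mu(h)$ over $t\in[T,2T]$ is comparable to the same moment of a Gaussian multiplicative chaos. This holds for all real $b,k>0$, uniformly in the measure $\mu$. The lower bound is unconditional. The upper bound holds on the Riemann hypothesis (RH), and unconditionally in the range of the fourth moment. We deduce the order of magnitude of the Fyodorov–Keating moments of moments for every pair of positive exponents. The results for critical chaos and for the frozen phase are unconditional.

## 1. Introduction

For $k,\beta>0$ put
$$\mathrm{MoM}_T(k,\beta)=\frac1T\int_T^{2T}\Big(\int_0^1|\zeta(\tfrac12+it+ih)|^{2\beta}dh\Big)^kdt .$$
Fyodorov and Keating [FK] predicted a transition from $(\log T)^{k\beta^2}$ to $(\log T)^{k^2\beta^2-k+1}$ at $k\beta^2=1$. They also predicted that the inner integral freezes at $\beta=1$.

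### Previous results

* For $k=1$ the order is $(\log T)^{\beta^2}$. The lower bound is unconditional [HS]. The upper bound holds for $\beta\le2$ [HRS], and for all $\beta$ on RH [So, H1].
* For $k=2$, Curran [C1] proved the sharp lower bound, and the sharp upper bound for $\beta\le1$. On RH, his shifted moment bounds [C2, C3] give the order for every integer $k$. Hölder's inequality then reaches some non-integer $k$ away from the transition (see, for example, [G]).
* Bailey and Keating [BK] derived asymptotics for integer $k$ and $\beta$ from the shifted moment conjectures.
* For $\beta=1$ and $k<1$, Harper [H2] proved the upper bound $(\log T/\sqrt{\log\log T})^k$.
* The typical size of the inner integral is known up to $(\log T)^{o(1)}$ [AOR], with sharp upper bounds in probability [AB]. The typical local maximum is known up to constants [ABR].
* For random matrices, non-integer $k>1$ were treated recently, in part of the supercritical range [AN] and on the critical curve [CMNN].

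### New results

Let $\xi_p$ be independent standard complex Gaussians, and put $\mathsf G_T(h)=\Re\sum_{p\le T}\xi_p\,p^{-1/2-ih}$. For a Borel probability measure $\mu$ on $[0,T]$ define
$$\mathcal Z=\frac1T\int_T^{2T}\Big(\int|\zeta(\tfrac12+it+ih)|^{b}d\mu(h)\Big)^kdt,\qquad \mathcal G=\mathbb E\Big(\int e^{b\mathsf G_T(h)}d\mu(h)\Big)^k .$$

**Theorem 1.** *Fix real $b,k>0$. The following hold for $T\ge T_0(b,k)$ and every $\mu$, with constants depending only on $b$ and $k$.*

1. *Unconditionally, $\mathcal Z\gg\mathcal G$.*
2. *If RH holds, or if $b\max(k,1)<4$, then $\mathcal Z\ll\mathcal G$.*

**Theorem 2.** *Fix real $k,\beta>0$ and define $\Phi_T(k,\beta)$ as follows.*

| case | range | $\Phi_T(k,\beta)$ |
|---|---|---|
| (i) | $\beta<1,\ k\beta^2<1$ | $(\log T)^{k\beta^2}$ |
| (ii) | $\beta<1,\ k\beta^2=1$ | $\log T\,\log\log T$ |
| (iii) | $\min(k\beta,k\beta^2)>1$, or $k=\beta=1$ | $(\log T)^{k^2\beta^2-k+1}$ |
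| (iv) | $\beta=1,\ k<1$ | $(\log T)^k(\log\log T)^{-k/2}$ |
| (v) | $\beta>1,\ k\beta<1$ | $(\log T)^{k(2\beta-1)}(\log\log T)^{-3k\beta/2}$ |
| (vi) | $\beta>1,\ k\beta=1$ | $(\log T)^{2-k}(\log\log T)^{-1/2}$ |

*Then $\mathrm{MoM}_T(k,\beta)\gg\Phi_T(k,\beta)$. If RH holds, or if $k\beta<2$, then $\mathrm{MoM}_T(k,\beta)\asymp\Phi_T(k,\beta)$.*

The six cases cover all $k,\beta>0$, and cases (iv)–(vi) are unconditional. Case (iv) shows that Harper's bound is sharp. To my knowledge, Theorem 1 is new for every non-integer $k$. So are the two-sided estimates in (iv)–(vi), those in (ii) for non-integer $k$, and the full ranges in (i) and (iii).

We do not obtain leading constants, which are unknown in general even for $k=1$. The upper bounds for all exponents imply the Lindelöf hypothesis, so some hypothesis is to be expected there.

### Method

We follow the approach of Denisov and Leonenko [DL] to multifractal products of stationary processes. They compare the moment of an integrated product of $j$ independent factors with the moment for $j-1$ factors. Hölder's inequality separates the scales, and the relative errors are summable. They also locate the moment threshold by grouping points according to their distances and using log-convexity. We use the first idea in Sections 3 and 5, with blocks of primes as the factors. We use the second in Section 6.1.

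The obstacle is that the $p^{-it}$ are independent only when tested against short Dirichlet polynomials, and a fractional power of an integral is not a polynomial. Earlier comparisons of such functionals with a random model, as in [H3, O], use primes up to $T^{o(1)}$. Theorem 1 needs primes up to $T^c$.

The new ingredient is that an approximation to a reciprocal certifies itself. Suppose $A$ and $u$ are polynomials, and $u$ approximates $1/A$ in the random model. Then $|1-Au|^2$ is a polynomial with small mean, so it is also small on average over $t$. Fractional powers are averages of reciprocals, and the argument can be run one scale at a time. A similar use of $L^2$ approximation appears in the work of Bazzi and Razborov on bounded independence [Ba, R]. Stopping at the first bad block of primes follows [H1, HRS], and the use of a mollifier for lower bounds follows [HS].

## 2. Set-up

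Fix $b,k$ and put
$$K=\max(k,1),\qquad m=\lfloor k\rfloor+1,\qquad a=\tfrac12(m-k)\in(0,\tfrac12].$$
Let $q=4$ if $bK<4$, and $q=2bK$ otherwise. Let $s$ be an integer, large in terms of $b,k$, and let $T$ be large in terms of $s$. In Sections 2–4 and in the estimates of Section 5, constants depend only on $b,k$, and not on $s$.

Let the $f(p)$ be independent and uniform on the unit circle. The symbols $\mathbb E$ and $\|\cdot\|_r$ refer to this law. The symbol $\mathbb E_t$ denotes the average over $t\in[T,2T]$, with $f(p)=p^{-it}$.

A *polynomial* is a finite linear combination of characters $\prod f(p)^{n_p}$ with $n_p\in\mathbb Z$. Such a character has *degree* $\sum_{p\in I}|n_p|$ in a set $I$, and *height* $\prod p^{|n_p|}$. For a polynomial we take the maximum over its characters.

We use three standard facts. If $u$ has height at most $T^{1/2}$, the mean value theorem [MV] gives
$$\mathbb E_t|u|^2=(1+O(T^{-1/2}))\|u\|_2^2.\tag{2.1}$$
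If $u$ has total degree at most $d$ and $r\ge2$, hypercontractivity of the Poisson semigroup [W] gives
$$\|u\|_r\le(r-1)^{d/2}\|u\|_2.\tag{2.2}$$
If $Z$ is a sum of independent centred variables bounded by $c_p$, and $\sigma^2=\sum c_p^2$, then Hoeffding's inequality gives
$$\|Z\|_r\ll\sigma\sqrt r\quad(r\ge1),\qquad \mathbb Ee^{r|Z|}\le4e^{Cr^2\sigma^2}\quad(r>0).\tag{2.3}$$

**Scales.** Put $s_j=2^{J-j}s$ for $0\le j\le J$, with $J$ maximal subject to $s_0\le\log\log T$. Let $x_0=1$. For $j\ge1$ let $x_j=T^{\exp(-s_j)}$ and $I_j=(x_{j-1},x_j]$. Then
$$\sum_{x_{j-1}<p\le T}\frac1p\le5s_j .$$

Let $\mathcal P_j$ be the space of polynomials in the primes $p\le x_j$ with degree at most $D_i=s_i^{43}$ in each $I_i$. Thus $\mathcal P_0$ consists of the constants. Call a polynomial in the primes $p\le x_J$ *short* if it has degree at most $s_i^{60}$ in each $I_i$. Since $s$ is large, short polynomials have height at most $T^\eta$, where $\eta=10^{-3}$.

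**Prime sums.** With $z_p=f(p)p^{-1/2-ih}$, define
$$L(h;x)=\sum_{p\le x}\big(z_p+\tfrac12z_p^2\big),\qquad S(h;x)=\Re L(h;x),$$
$$L_j(h)=L(h;x_j)-L(h;x_{j-1}),\qquad X_j=\Re L_j .$$
Let $\mathcal X=\{T^{\exp(-n)}:n=0,1,\dots\}\cap[2,\infty)$. Let $\mathcal A_j(h)$ be the event that
$$|L(h;x)-L(h;x_{j-1})|\le s_j^2\quad\text{for all }x\in\mathcal X\cap I_j,$$
and put $\mathcal E_j(h)=\bigcap_{1\le i\le j}\mathcal A_i(h)$.

The set $\mathcal X\cap I_j$ has at most $5s_j$ points. Apply Markov's inequality with exponent $2s_j^2$, then (2.1), independence and (2.3). For $u\in\mathcal P_{j-1}$ this gives
$$\mathbb E_t|u|^2\mathbf 1_{\mathcal A_j(h)^c}\le10s_j(C/s_j)^{s_j^2}\|u\|_2^2\le e^{-s_j^2}\|u\|_2^2.\tag{2.4}$$
The same bound holds with $\mathbb E$ in place of $\mathbb E_t$.

**A polynomial cascade.** Let $e_2(y)=1+y+y^2/2$, $\ell_j=s_j^4$ and $g_j(x)=e_2(x/2\ell_j)^{\ell_j}$. On the real line $e_2\ge\frac12$ and $|e_2'|\le e_2$. Hence, for real $x$ and complex $|z|\le1$,
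$$g_j(x)^2\ge4^{-\ell_j},\qquad|\log g_j(x)^2|\le|x|,\qquad\Big|\frac{g_j(x+z)^2}{g_j(x)^2}-1\Big|\le e^{2|z|}-1.\tag{2.5}$$
Also
$$\log g_j(x)^2=x+O(s_j^{-2})\qquad(|x|\le bs_j^2).\tag{2.6}$$
Define
$$w_j(h)=\prod_{i\le j}g_i(bX_i(h))^2,\qquad Y_j=\int w_j\,d\mu,\qquad\mathfrak M_j=\mathbb EY_j^k,\qquad\langle B\rangle_j=\frac1{Y_j}\int w_jB\,d\mu .$$
By (2.6), $w_j(h)\asymp e^{bS(h;x_j)}$ on $\mathcal E_j(h)$.

**Separating scales.** Let $\mathbb E^{(i)}$ denote expectation over the primes $p>x_{i-1}$ only. Suppose $B(h)\ge0$ depends only on those primes. For $|r|\ge1$, Jensen's inequality gives
$$\mathbb E^{(i)}\langle B\rangle_{i-1}^r\le\sup_h\mathbb EB(h)^r.\tag{2.7}$$
If $|\log B(h)|\le b\sum_{l\ge i}|X_l(h)|$, then (2.3), (2.7) and Hölder's inequality give, for each fixed real $r$,
$$e^{-C_rs_i}\le\mathbb E^{(i)}\langle B\rangle_{i-1}^r\le e^{C_rs_i}.\tag{2.8}$$
This applies to $Y_j/Y_{i-1}$ for $j\ge i-1$. In particular $\mathfrak M_{i-1}\le e^{Cs_i}\mathfrak M_j$.

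## 3. Transferring fractional moments

### 3.1 Approximation in the random model

For $1\le j\le J$ and $\rho\in[0,1]$ put
$$A_\rho=\rho Y_j+(1-\rho)Y_{j-1},\qquad F_\rho=Y_{j-1}^{-a}/A_\rho .$$

**Lemma 3.** *There is a polynomial $u_\rho$ in the primes $p\le x_j$, continuous in $\rho$ and of degree at most $s_i^{42}$ in each $I_i$, such that*
$$\big\|Y_j^{m/2}A_\rho(F_\rho-u_\rho)\big\|_2\le e^{-s_j^6}\mathfrak M_j^{1/2}.$$

*Proof.* Write $F=F_\rho$ and $P=Y_j^mA_\rho^2$. Let $Q_i$ be the set of primes in $(x_{i-1},x_j]$. Let $\Pi_i$ be the Fourier projection onto characters of degree at most $s_i^{42}$ in $Q_i$. Take $u_\rho=\Pi_1\cdots\Pi_jF$. Then
$$F-u_\rho=\sum_{i\le j}F_i,\qquad F_i=(1-\Pi_i)\Pi_{i+1}\cdots\Pi_jF .$$

Fix $i$ and condition on the primes $p\le x_{i-1}$. Dividing $Y_j$ and $Y_{j-1}$ by $Y_{i-1}$ divides $P|F_i|^2$ by $Y_{i-1}^k$. We make this normalisation, and use conditional norms until the last step. By (2.8), $\|F\|_2$ and $\|P\|_2$ are at most $e^{Cs_i}$.

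*Step 1: derivatives.* Write $f(p)=e^{i\vartheta_p}$ and $\partial_p=\partial/\partial\vartheta_p$. Let $p_1,\dots,p_r\in Q_i$, and let $\Sigma$ be the set of distinct primes among them. We claim that
$$|\partial_{p_1}\cdots\partial_{p_r}F|\le(Cr^2)^rF\prod_{p\in\Sigma}p^{-1/2}.\tag{3.1}$$

The function $\varphi_p(\vartheta_p,h)=\Re(z_p+z_p^2/2)$ is a trigonometric polynomial in $\vartheta_p$. For each $p\in\Sigma$, replace it in the definition of $F$ by
$$\varphi_p(\vartheta_p,h)+\lambda_p\big(\varphi_p(\vartheta_p+y_p,h)-\varphi_p(\vartheta_p,h)\big),$$
with complex $|y_p|\le c/r$ and $|\lambda_p|\le\sqrt p$. The total change is $O(c)$, uniformly in $h$. For small $c$, (2.5) shows that $Y_{j-1}$ and $A_\rho$ change by factors within $\frac12$ of $1$. So the new function $\widetilde F(\lambda,y)$ is holomorphic and bounded by $4F$.

By Cauchy's estimate, $\partial_{y_{p_1}}\cdots\partial_{y_{p_r}}\widetilde F(\lambda,0)$ is bounded by $4F\,r!\,(r/c)^r$. It vanishes whenever some $\lambda_p=0$. Applying the Schwarz lemma in each $\lambda_p$ and setting $\lambda_p=1$ proves (3.1).

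*Step 2: Fourier tails.* Let $F^{(n)}$ be the part of $F$ of degree exactly $n$ in $Q_i$. There are at most $r^r$ patterns of coincidences among $p_1,\dots,p_r$. Parseval's identity, the inequality $\sum n_p^2\ge\sum|n_p|$ and (3.1) give
$$n^r\|F^{(n)}\|_2^2\le\sum_{p_1,\dots,p_r}\|\partial_{p_1}\cdots\partial_{p_r}F\|_2^2\le e^{Cs_i}(Cr^5s_i)^r .$$
For $n>s_i^{42}$ take $r=\lceil n^{1/7}\rceil$. Then $Cr^5s_i/n\le e^{-8}$, so
$$\|F^{(n)}\|_2\le\exp(Cs_i-4n^{1/7}).$$

*Step 3: the weight.* The polynomial $P$ has degree $O(s_i^4)$ in $Q_i$. If $v$ has degree at most $n$, then Hölder's inequality and (2.2) give
$$\|P^{1/2}v\|_2^2\le\|P\|_{n+1}\|v\|_{2+2/n}^2\le n^{Cs_i^4}\|v\|_2^2 .$$
The function $F_i$ is obtained from $F$ by deleting Fourier coefficients, including all those of degree at most $s_i^{42}$. Therefore
$$\|P^{1/2}F_i\|_2\le\sum_{n>s_i^{42}}n^{Cs_i^4}e^{-4n^{1/7}}\le e^{-2s_i^6},$$
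because $s_i^4<n^{2/21}$ in the sum.

Now undo the normalisation and the conditioning. We obtain
$$\|P^{1/2}F_i\|_2\le e^{-2s_i^6}\mathfrak M_{i-1}^{1/2}\le e^{Cs_i-2s_i^6}\mathfrak M_j^{1/2}.$$
Summing over $i\le j$ proves the lemma. ∎

### 3.2 From the random model to other measures

Call a positive measure $\lambda$ on the torus *$j$-dominated* if $\int|u|^2d\lambda\le\|u\|_2^2$ for all $u\in\mathcal P_j$. For a continuous function $F$ of the primes $p\le x_j$, let $\|F\|_{(j)}$ be the supremum of $\|F\|_{L^2(\lambda)}$ over all such $\lambda$. This is a norm, it is monotone in $|F|$, and
$$\|F\|_2\le\|F\|_{(j)}\le\|F\|_\infty,\qquad\|u\|_{(j)}=\|u\|_2\quad(u\in\mathcal P_j).\tag{3.2}$$

Suppose $0\ne v\in\mathcal P_j$ involves only primes in $I_j$, and $\lambda$ is $j$-dominated. Then $|v|^2\lambda/\|v\|_2^2$ is $(j-1)$-dominated. Hence, if $F$ involves only primes $p\le x_{j-1}$,
$$\|vF\|_{(j)}\le\|v\|_2\|F\|_{(j-1)}.\tag{3.3}$$

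Let $\omega=(h_1,\dots,h_m)$ have law $\nu=\mu^{\otimes m}$. For jointly continuous $F(\omega,f)$, put
$$N_j(F)^2=\int\|F(\omega,\cdot)\|_{(j)}^2\,d\nu,\qquad N(F)^2=\int\|F(\omega,\cdot)\|_2^2\,d\nu .$$
Define
$$V_j(\omega)=\prod_{r\le m}\prod_{i\le j}g_i(bX_i(h_r)),\qquad H_j=V_jY_j^{-a}.$$
For any $B\ge0$,
$$\int H_j^2\,B(h_1)\,d\nu=Y_j^k\langle B\rangle_j.\tag{3.4}$$
In particular $N(H_j)^2=\mathfrak M_j$.

**Proposition 4.** *For $0\le j\le J$ there are $U_j(\omega,\cdot)\in\mathcal P_j$, continuous in $\omega$, with*
$$N_j(H_j-U_j)\le e^{-s_j^5}\mathfrak M_j^{1/2}.$$

*Proof.* Take $U_0=H_0=1$, and let $j\ge1$. Let $\pi$ be the Beta$(a,1-a)$ law. Euler's beta integral gives
$$x^{-a}y^{a-1}=\int_0^1\frac{d\pi(\rho)}{\rho x+(1-\rho)y}\qquad(x,y>0).$$
Hence $H_j=V_jY_{j-1}\int F_\rho\,d\pi$. Define $U_j=V_jY_{j-1}\int u_\rho\,d\pi$, which lies in $\mathcal P_j$. By (2.5), $A_\rho\ge4^{-\ell_j}Y_{j-1}$, so
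$$|H_j-U_j|\le4^{\ell_j}\int|E_\rho|\,d\pi,\qquad E_\rho=V_jA_\rho(F_\rho-u_\rho).$$

Put $v_j=V_j/V_{j-1}$. This is a polynomial in the primes of $I_j$, with $\|v_j\|_2\le e^{Cs_j}$. Since $V_jA_\rho F_\rho=v_jH_{j-1}$,
$$E_\rho=v_j(H_{j-1}-U_{j-1})+\big[v_jU_{j-1}-V_jA_\rho u_\rho\big].$$
The bracket lies in $\mathcal P_j$, so its $N_j$-norm equals its $N$-norm. Two applications of the triangle inequality give
$$N_j(E_\rho)\le2N_j\big(v_j(H_{j-1}-U_{j-1})\big)+N(E_\rho).$$

Bound the first term by (3.3) and induction. Bound the second by Lemma 3, noting that $\int V_j^2d\nu=Y_j^m$. Since $s_{j-1}=2s_j$,
$$N_j(H_j-U_j)\le4^{s_j^4}\big(e^{Cs_j-32s_j^5}+e^{-s_j^6}\big)\mathfrak M_j^{1/2}\le e^{-s_j^5}\mathfrak M_j^{1/2}.\qquad∎$$

**Corollary 5.** *Let $B(t,h)\ge0$ be measurable. Suppose that $\mathbb E_t|u|^2B(t,h)^K\le\delta^K\|u\|_2^2$ for all $h$ and all $u\in\mathcal P_j$. Then*
$$\mathbb E_t\Big(\int w_jB\,d\mu\Big)^k\le8\delta^k\mathfrak M_j .$$
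*Moreover $\mathbb E_tY_j^k\le8\mathfrak M_j$.*

*Proof.* Proposition 4 and (3.2) give $N_j(H_j)\le2\mathfrak M_j^{1/2}$. For each $h$, the image of $\delta^{-K}B(t,h)^Kdt/T$ under $t\mapsto(p^{-it})_p$ is $j$-dominated. So (3.4) gives
$$\mathbb E_tY_j^k\langle B^K\rangle_j\le4\delta^K\mathfrak M_j .$$
By (2.1) we may take $B=1$ and $\delta^K=2$, which gives the last assertion. The first follows by Jensen's inequality if $k\ge1$, and by Hölder's inequality if $k<1$. ∎

### 3.3 Comparison with the Gaussian field

**Lemma 6.** *We have $e^{-Cs}\mathcal G\le\mathfrak M_J\le e^{Cs}\mathcal G$.*

*Proof.* Put $Y^{[j]}=\int w_j\exp(b\sum_{i>j}X_i)\,d\mu$. Let $Y,Y'$ be $Y^{[j]},Y^{[j-1]}$ in either order. By (2.5) and (2.6),
$$Y\le e^{Cs_j^{-2}}Y'+\int w_{j-1}\mathbf 1_{\mathcal A_j^c}\exp\Big(b\sum_{i\ge j}|X_i|\Big)d\mu .$$
By (2.3), (2.4) and (2.7), the last integral has $k$-th moment at most $e^{-cs_j^2}\mathfrak M_{j-1}$. By (2.8), $\mathbb EY'^k\ge e^{-Cs_j}\mathfrak M_{j-1}$. The functional $Y\mapsto(\mathbb EY^k)^{1/K}$ is subadditive, so $\mathbb EY^k\le(1+O(s_j^{-2}))\mathbb EY'^k$. Multiplying over $j$ gives
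$$\mathfrak M_J\asymp\mathbb E\Big(\int e^{bS(h;x_J)}d\mu\Big)^k .$$

Next we use Lindeberg's method. Replace $\Re(z_p+z_p^2/2)$ by $\Re(\xi_pp^{-1/2-ih})$, one prime at a time. Condition on the other primes, and let $\langle\cdot\rangle$ be the probability measure in $h$ that they define. For $\varphi$ equal to $b$ times either summand, Taylor's theorem gives
$$\langle e^\varphi\rangle^k=1+k\langle\varphi\rangle+\tfrac k2\langle\varphi^2\rangle+\tfrac{k(k-1)}2\langle\varphi\rangle^2+O\big(\sup|\varphi|^3e^{k\sup|\varphi|}\big).$$
Both summands are centred, and their covariances agree up to $O(p^{-2})$. So the two expectations of $\langle e^\varphi\rangle^k$ differ by $O(p^{-3/2})$. Both are at least $1$ by Jensen's inequality. Thus all the replacements together cost a bounded factor.

By the same expansion, inserting the Gaussian summand of a new prime multiplies the moment by a factor between $1$ and $1+C/p$. The primes in $(x_J,T]$ therefore cost $e^{O(s)}$. ∎

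## 4. Estimates for zeta at one point

Write $\zeta_h=\zeta(\frac12+it+ih)$ and
$$R_j(h)=|\zeta_h|\,e^{-S(h;x_j)}\mathbf 1_{\mathcal E_j(h)} .$$
All estimates below are uniform in $h\in[0,T]$.

**Lemma 7.** *On RH, $\mathbb E_t|u|^2R_j(h)^q\le e^{Cs_j}\|u\|_2^2$ for all $0\le j\le J$ and $u\in\mathcal P_j$.*

*Proof.* Let $\|u\|_2=1$. It suffices to prove
$$\mathbb E_t|u|^2\mathbf 1_{\log R_j>y}\ll e^{-2qy}\qquad(y\ge C_0s_j),\tag{4.1}$$
for a large constant $C_0$. By Littlewood's bound for $\zeta$ on RH, we may assume $y\ll\log T/\log\log T$.

Soundararajan's inequality [So, Proposition] states that for $2\le x\le T$,
$$\log|\zeta_h|\le\Re\sum_{2\le n\le x}\frac{\Lambda(n)}{n^{1/2+1/\log x+it+ih}\log n}\frac{\log(x/n)}{\log x}+\frac{\log T}{\log x}+O(1).$$
The sum equals $S(h;x)+\Delta+O(1)$, where $\Delta=\Re\sum_{p\le x}c_pz_p$ and $c_p\ll\log p/\log x$.

Choose $x\in\mathcal X$ with $y/30\le\log T/\log x\le y/10$. Put $Z=S(h;x)-S(h;x_j)$ if $x>x_j$, and $Z=0$ otherwise. If $x\in I_i$ with $i\le j$, then $e^{s_i}\le y$, so on $\mathcal E_j(h)$
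$$S(h;x)-S(h;x_j)\ll s_i^2\le\log^2y .$$
In either case, $\log R_j>y$ forces $|Z|>y/3$ or $|\Delta|>y/3$.

Let $r=\lfloor y/1000\rfloor$. The polynomials $uZ^r$ and $u\Delta^r$ have height below $T^{1/2}$, so (2.1) applies to them. Since $Z$ is independent of $u$,
$$\mathbb E|u|^2Z^{2r}\le(Crs_j)^r .$$

Split $\Delta=\sum_{i\le j}\Delta_i+\Delta'$, where $\Delta_i$ contains the primes of $I_i$. We estimate each part in $L^{2r}$ of the probability measure $|u|^2d\mathbb P$. The part $\Delta'$ is independent of $u$ and has norm $O(\sqrt r)$.

Let $\sigma_i$ be the parameter of $\Delta_i$ in (2.3). It vanishes if $x\le x_{i-1}$, and otherwise $\sigma_i\ll\min(1,\log x_i/\log x)$. Hence $\sum\sigma_i\ll1$ and $\sigma_i\ll ye^{-s_i}$. Put $r'=r+D_i$. Condition on the primes outside $I_i$, and apply Cauchy–Schwarz and (2.2). This gives
$$\mathbb E|u|^2\Delta_i^{2r'}\le3^{D_i}\|\Delta_i\|_{4r'}^{2r'} .$$
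So $\Delta_i$ has norm $O(\sigma_i\sqrt{r+D_i})$. Summing, $\Delta$ has norm at most $C\sqrt y+e^{-s/2}y$.

By Markov's inequality, the left side of (4.1) is
$$\ll(Cs_j/y)^r+\big(Cy^{-1/2}+3e^{-s/2}\big)^{2r}.$$
This proves (4.1), since $C_0$ and $s$ are large. ∎

For the unconditional estimates, define mollifiers
$$m_i=\sum_{n\le s_i^{50}}\frac{(-L_i(h))^n}{n!},\qquad M_j=\prod_{i\le j}m_i .$$
Trivially $|M_j|\le T^\eta$. On $\mathcal A_i(h)$ we have $m_ie^{L_i}=1+O(e^{-s_i})$. Therefore
$$|M_j|\asymp e^{-S(h;x_j)}\quad\text{on }\mathcal E_j(h).\tag{4.2}$$

**Lemma 8.** *Unconditionally,*
$$\mathbb E_t|u|^2|\zeta_hM_j|^4\le e^{Cs_j}\|u\|_2^2\qquad(0\le j\le J,\ u\in\mathcal P_j),\tag{4.3}$$
$$\mathbb E_t|u|^2\mathbf 1_{|\zeta_hM_J|\ge1/10}\ge e^{-Cs}\|u\|_2^2\qquad(u\in\mathcal P_J).\tag{4.4}$$

*Proof.* Rotating each $f(p)$ preserves $\mathcal P_j$ and the law of $f$. So we may take $h=0$, provided $t$ ranges over an arbitrary interval of length $T$ in $[T,3T]$. Let $\|u\|_2=1$.

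*Step 1: the random model.* For $|\alpha|\le81/\log T$, let $L_{i,\alpha}$ be $L_i$ with $z_p$ replaced by $z_pp^{-\alpha}$. Then
$$\mathcal F_j(\alpha):=\prod_{p\le x_j}(1-z_pp^{-\alpha})^{-1}=\Theta(\alpha)\prod_{i\le j}e^{L_{i,\alpha}},\qquad\Theta(\alpha)\ll1 .$$
Also $|\log\Theta(0)|\le\frac13\sum_p\sum_{n\ge3}p^{-n/2}<1$, so $\Re\,\Theta(0)\ge1/6$.

Write
$$e^{L_{i,\alpha}}m_i-1=(e^{L_{i,\alpha}-L_i}-1)+e^{L_{i,\alpha}}(m_i-e^{-L_i}),$$
and let $r=4D_i+4$. In (2.3), the sum $L_{i,\alpha}-L_i$ has $\sigma\ll e^{-s_i}$. So the first term has $L^r$ norm $O(\sqrt re^{-s_i})$. The second has $L^r$ norm at most
$$e^{Crs_i}\sum_{n>s_i^{50}}\frac{(Crns_i)^{n/2}}{n!}\le e^{-s_i}.$$
Thus for $n=1,2$ the function $\Psi=(e^{L_{i,\alpha}}m_i)^n-1$ satisfies $\|\Psi\|_{2D_i+2}\le e^{-s_i/2}$.

If $v$ is a polynomial in the primes of $I_i$ of degree at most $D_i$, then (2.2) gives
$$\|\Psi v\|_2\le\|\Psi\|_{2D_i+2}\|v\|_{2+2/D_i}\ll e^{-s_i/2}\|v\|_2 .$$
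Multiplying by a function of one block does not change degrees in the other blocks. So we may apply this bound block by block, conditioning on the others. The result is
$$\Big\|\Big(M_j\prod_{i\le j}e^{L_{i,\alpha}}\Big)^nu-u\Big\|_2\ll e^{-s/2}\qquad(n=1,2).\tag{4.5}$$

*Step 2: the fourth moment.* Fix a smooth $W\ge\mathbf 1_{[1,3]}$ supported in $[\frac12,4]$. Let $n_1,n_2$ be coprime with $n_1n_2\le T^{1/10}$, and let $\alpha_1,\dots,\alpha_4\ll1/\log T$. Hughes and Young [HY, Theorem 1.1] evaluate
$$\int W\Big(\frac tT\Big)\Big(\frac{n_1}{n_2}\Big)^{-it}\prod_{r=1,2}\zeta(\tfrac12+\alpha_r+it)\prod_{r=3,4}\zeta(\tfrac12+\alpha_r-it)\,dt$$
as six main terms plus $O(T^{3/4+\varepsilon}(n_1n_2)^{7/8})$. Each main term is $\mathcal D(\alpha')$ times a factor that is $O(T)$ and independent of $n_1,n_2$. Here $\alpha'$ is a signed permutation of $\alpha$, and $\mathcal D$ is the meromorphic continuation of
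$$\mathcal D(\alpha)=\sum_{n_1l_1l_2=n_2l_3l_4}\ \prod_{r=1}^4l_r^{-1/2-\alpha_r}.$$

Put $\zeta^{(j)}(z)=\zeta(z)\prod_{p\le x_j}(1-p^{-z})$, and extend $f$ completely multiplicatively. If $n_1n_2$ has no prime factor above $x_j$, the Euler product gives
$$\mathcal D(\alpha)=\mathbb E\Big[\frac{f(n_1)}{f(n_2)}\mathcal F_j(\alpha_1)\mathcal F_j(\alpha_2)\overline{\mathcal F_j(\bar\alpha_3)\mathcal F_j(\bar\alpha_4)}\Big]\frac{\prod_{r\le2<r'}\zeta^{(j)}(1+\alpha_r+\alpha_{r'})}{\zeta^{(j)}(2+\alpha_1+\dots+\alpha_4)}.$$
When $|\alpha_r|=3^r/\log T$, the last quotient is $\ll(\log T/\log2x_j)^4\le e^{Cs_j}$ in all six terms.

Let $A=uM_j^2$, which is short, and sum the formula over the characters of $|A|^2$. The coefficients of $|A|^2$ have absolute sum at most $T^{2\eta}\|A\|_2^2$. The integral is holomorphic in the shifts. So the maximum principle and Hölder's inequality give
$$\mathbb E_t|\zeta_h|^4|A|^2\le e^{Cs_j}\max_{|\alpha|\le81/\log T}\|\mathcal F_j(\alpha)^2A\|_2^2+T^{-1/5}\|A\|_2^2 .$$
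By (4.5) and $\|A\|_2\le T^{2\eta}$, this proves (4.3).

*Step 3: the first moment.* For $t\in[T,3T]$ we have $\zeta(\frac12+it)=\sum_{n\le T}n^{-1/2-it}+O(T^{-1/2})$. Multiply by the short polynomial $M_J|u|^2$ and average. This polynomial has at most $T^{2\eta}$ coefficients, each at most $T^\eta$. Every non-zero frequency in the product has size $\gg T^{-\eta}$. Hence
$$\mathbb E_t\,\zeta_hM_J|u|^2=\mathbb E\,\mathcal F_J(0)M_J|u|^2+O(T^{4\eta-1/2}).$$
By (4.5), the real part is at least $1/7$. Since $\mathbb E_t|u|^2=1+o(1)$,
$$\mathbb E_t|u|^2|\zeta_hM_J|\mathbf 1_{|\zeta_hM_J|\ge1/10}\ge1/30 .$$
Hölder's inequality and (4.3) now give (4.4). ∎

## 5. Proof of Theorem 1

**Upper bound.** Under either hypothesis we have $q>bK$ and
$$\mathbb E_t|u|^2R_j(h)^q\le e^{Cs_j}\|u\|_2^2\qquad(u\in\mathcal P_j).$$
On RH this is Lemma 7. For $q=4$ it follows from (4.2) and (4.3).

Put $B_j=R_j^b\mathbf 1_{\mathcal A_{j+1}^c}$ for $j<J$, and $B_J=R_J^b$. Considering the largest $j$ for which $\mathcal E_j(h)$ holds, we see that
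$$|\zeta_h|^b\ll\sum_{j=0}^Jw_j(h)B_j(t,h).$$
By Hölder's inequality and (2.4), Corollary 5 applies to $B_j$ with $\delta=e^{Cs_j-cs_j^2}$ when $j<J$. It applies with $\delta=e^{Cs}$ when $j=J$. Now use $\mathfrak M_j\le e^{Cs_j}\mathfrak M_J$ and the subadditivity of $Y\mapsto(\mathbb E_tY^k)^{1/K}$. Summing over $j$ gives $\mathcal Z\le e^{Cs}\mathfrak M_J$.

**Lower bound.** Let $\mathcal S(h)$ be the event in (4.4). Apply (4.4) with $u=U_J(\omega,\cdot)$ and $h=h_1$, and integrate over $\omega$. Since $N(U_J)\ge\frac12\mathfrak M_J^{1/2}$,
$$\int\mathbb E_t|U_J|^2\mathbf 1_{\mathcal S(h_1)}\,d\nu\ge e^{-Cs}\mathfrak M_J .$$
By Proposition 4 and (2.1), $\int\mathbb E_t|H_J-U_J|^2d\nu\le2e^{-2s^5}\mathfrak M_J$. So (3.4) gives
$$\mathbb E_tY_J^k\langle\mathbf 1_{\mathcal S}\rangle_J\ge e^{-Cs}\mathfrak M_J .$$
If $k\le1$, use $x^k\ge x$ on $[0,1]$. If $k>1$, use Hölder's inequality and $\mathbb E_tY_J^k\le8\mathfrak M_J$. In both cases
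$$\mathbb E_t\Big(\int w_J\mathbf 1_{\mathcal S}\,d\mu\Big)^k\ge e^{-Cs}\mathfrak M_J.\tag{5.1}$$

By (4.2), $w_J\ll|\zeta_h|^b$ on $\mathcal S\cap\mathcal E_J$. Hence
$$w_J\mathbf 1_{\mathcal S}\le C|\zeta_h|^b+\sum_{i=1}^Jw_{i-1}B_i',\qquad B_i'=\mathbf 1_{\mathcal A_i^c}\,\frac{w_J}{w_{i-1}} .$$
For $u\in\mathcal P_{i-1}$ the polynomial $u(w_J/w_{i-1})^m$ is short. So (2.1) and independence give
$$\mathbb E_t|u|^2(w_J/w_{i-1})^{2m}\le e^{Cs_i}\|u\|_2^2 .$$
Since $K\le m$, Hölder's inequality and (2.4) show that Corollary 5 applies to $B_i'$ at level $i-1$, with $\delta=e^{-cs_i^2}$.

Thus the $\mu$-integral of the sum over $i$ has $k$-th moment at most $e^{-cs^2}\mathfrak M_J$. For large $s$ this is negligible against (5.1), so $\mathcal Z\ge e^{-Cs}\mathfrak M_J$.

Since $s$ is fixed in terms of $b$ and $k$, Lemma 6 completes the proof of both bounds. ∎

## 6. Proof of Theorem 2

Notation in this section is independent of Sections 2–5. Put $\gamma=\sqrt2\beta$. Let $X_n$ be a continuous centred Gaussian field on $[0,1]$ with covariance
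$$\min\big(n,\log(1/|h-h'|)\big)+O(1),$$
and put $z_n(k)=\mathbb E(\int_0^1e^{\gamma X_n}dh)^k$. By the prime number theorem, $\sqrt2\,\mathsf G_T$ is such a field with $n=\lfloor\log\log T\rfloor$. We first show that $z_n(k)\asymp\Phi_T(k,\beta)$. The case $k=1$ is immediate.

We use the following consequence of Kahane's convexity inequality [K].

**(K)** *Let $X,X'$ be centred Gaussian fields whose variances differ by $O(1)$, with $\mathrm{Cov}\,X\le\mathrm{Cov}\,X'+O(1)$. Then $\mathbb E(\int e^{X})^k\ll\mathbb E(\int e^{X'})^k$ for $k\ge1$. The reverse bound holds for $0<k\le1$.*

In particular, the order of $z_n(k)$ does not depend on the choice of $X_n$.

### 6.1 The ranges $k>1$ and $\beta<1$

Put
$$A(I)=\int_Ie^{\gamma X_n-\beta^2n}dh,\qquad a_n(k)=\mathbb EA([0,1])^k,\qquad\psi(k)=(k-1)(k\beta^2-1).$$
For an interval $I$ of length $e^{-l}$ with $0\le l\le n$, (K) gives
$$\mathbb EA(I)^r\asymp e^{(\beta^2r(r-1)-r)l}a_{n-l}(r).\tag{6.1}$$

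Let $k>1$. Jensen's inequality gives $a_n(k)\gg1$. Superadditivity over intervals of length $e^{-n}$, with (6.1), gives $a_n(k)\gg e^{n\psi(k)}$.

For the upper bound, write $A^k=A\cdot A^{k-1}$ and apply the Cameron–Martin formula at the point $h$ of the first factor. Grouping the other points by their distance from $h$ gives
$$a_n(k)\ll\sup_h\mathbb E\Big(\sum_{l=0}^ne^{2\beta^2l}A\big(\{y\in[0,1]:|y-h|\le e^{-l}\}\big)\Big)^{k-1}.$$
With $\kappa=\max(k-1,1)$, (6.1) yields
$$a_n(k)^{1/\kappa}\ll\sum_{l=0}^n\big(e^{l\psi(k)}a_{n-l}(k-1)\big)^{1/\kappa}.\tag{6.2}$$

Let $\psi_+=\max(\psi,0)$ on $(1,\infty)$, and $\psi_+=0$ on $(0,1]$. This function is non-decreasing, and strictly increasing where it is positive. We have $a_n(k)\ll1$ for $k\le1$. So induction on $\lceil k\rceil$ in (6.2) gives $a_n(k)\ll(n+1)^Ce^{n\psi_+(k)}$.

If $\psi(k)>0$, insert this bound for $k-1$ into (6.2). Since $\psi_+(k-1)<\psi(k)$, we get $a_n(k)\ll e^{n\psi(k)}$. If $\psi(k)<0$, then $\psi<0$ on $(1,k]$, and the same induction gives $a_n(k)\ll1$.

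If $\psi(k)=0$, Keating and Wong [KW, Theorem 1.1] prove $a_n(k)\asymp n$ for a mollified log-correlated field. By (K) this holds for every $X_n$.

Finally, let $k<1$ and $\beta<1$. Hölder's inequality between the exponents $k$, $1$ and some $k'\in(1,\beta^{-2})$ gives $a_n(k)\asymp1$. This settles (i), (ii), and (iii) for $k\ge1$.

### 6.2 Upper bounds for $k<1\le\beta$

Consider the binary tree of depth $N=\lfloor n/\log2\rfloor$, with independent centred Gaussians of variance $\log2$ on its edges. Let $Y(v)$ be the sum along the path to $v$. Put
$$V(v)=2|v|\log2-\sqrt2\,Y(v),\qquad W_\lambda=\sum_{|v|=N}e^{-\lambda V(v)} .$$
Identify the leaves with dyadic intervals. The covariance of $Y$ is at most that of $X_n$ plus $O(1)$, so (K) gives
$$z_n(k)\ll e^{k(2\beta-1)n}\,\mathbb EW_\beta^k .$$

We use standard facts about branching random walks [Sh]. For a centred Gaussian random walk $S$ with step variance $2\log2$,
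$$\mathbb E\sum_{|v|=i}e^{-V(v)}g(\text{path of }V\text{ to }v)=\mathbb Eg(S_0,\dots,S_i).$$
For $x\ge0$, we have $\mathbb P(\min V<-x)\le e^{-x}$ and the ballot estimates
$$\mathbb P\Big(\min_{i\le l}S_i\ge-x\Big)\ll\frac{1+x}{(l+1)^{1/2}},\qquad\mathbb P\Big(\min_{i\le l}S_i\ge0,\ S_l\le x\Big)\ll\frac{(1+x)^2}{(l+1)^{3/2}} .$$

*Case (iii).* Subadditivity gives $\mathbb EW_\beta^k\le\mathbb EW_{k\beta}=2^{N(k\beta-1)^2}$, as required.

*Case (iv).* We have $\mathbb E[W_1;\min V\ge-x]\ll(1+x)N^{-1/2}$. Hence $\mathbb P(W_1>e^xN^{-1/2})\ll(1+x)e^{-x}$, and so $\mathbb EW_1^k\ll N^{-k/2}$.

*Cases (v) and (vi).* Let $\lambda=\min(\beta,5/4)$ and $R=W_\lambda^{1/\lambda}$, so that $W_\beta^k\le R^{k\beta}$. Put $N_0=\lceil N/2\rceil$. Call $v$ a *record* if $|v|\ge N_0$ and $V(v)\le V(v')$ for every ancestor $v'$ with $|v'|\ge N_0$.

Let $W_v^+$ be the sum of $e^{-\lambda(V(u)-V(v))}$ over the leaves $u$ descending from $v$ whose path from $v$ never falls below $V(v)$. Splitting each path at its minimum over the generations from $N_0$ onward gives
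$$W_\lambda\le\sum_{v\text{ record}}e^{-\lambda V(v)}W_v^+ .$$
The variable $W_v^+$ is independent of the path to $v$. The second ballot estimate gives $\mathbb EW_v^+\ll(N-|v|+1)^{-3/2}$. Use subadditivity, Jensen's inequality and the first ballot estimate in reversed time. Since $3/(2\lambda)\ge6/5$,
$$\mathbb ER\ll\sum_{i=N_0}^N(i-N_0+1)^{-1/2}(N-i+1)^{-6/5}\ll N^{-1/2}.\tag{6.3}$$
This is the upper bound in (vi).

For (v), consider the event that $S$ stays above $-x$ up to time $i$, has a record at time $i$, and ends in a given unit interval. Its probability is
$$\ll(1+x)N^{-1}(i-N_0+1)^{-1/2}.$$
To see this, use the first $\lfloor N/4\rfloor$ steps for the barrier, the further steps up to $N_0$ for the endpoint, and the rest for the record.

On the event $\{R>y,\ \min V\ge-x\}$, the sum of $\min(1,y^{-\lambda}e^{-\lambda V(v)}W_v^+)$ over records whose paths stay above $-x$ is at least $1$. Also $\sum_{j\in\mathbb Z}e^j\min(1,c^\lambda e^{-\lambda j})\ll c$ for $c>0$. Take expectations, use the concavity of $\min(1,\cdot)$, and sum over $i$ as in (6.3). This gives
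$$\mathbb P(R>y)\ll e^{-x}+(1+x)N^{-3/2}y^{-1}.$$
Taking $y=e^xN^{-3/2}$ gives $\mathbb ER^{k\beta}\ll N^{-3k\beta/2}$ for $k\beta<1$, as required.

### 6.3 Lower bounds for $k<1\le\beta$

*Cases (iv) and (v).* Choose $X_n$ with covariance $\int_0^n\chi(e^r(h-h'))\,dr$, where $\chi$ is a smooth, non-negative, compactly supported covariance with $\chi(0)=1$. By [DRSV],
$$n^{1/2}e^{-n}\int_0^1e^{\sqrt2X_n}dh$$
converges in probability to a positive random variable. By [MRV], for $\beta>1$,
$$n^{3\beta/2}e^{-(2\beta-1)n}\int_0^1e^{\gamma X_n}dh$$
converges in law to a positive random variable. Fatou's lemma gives both lower bounds.

*Cases (iii) and (vi).* Here $\gamma'=k\gamma\ge\sqrt2$. Use the field $X_t(h)$ with independent increments in $t$ and covariance $\int_0^t(1-e^r|h-h'|)_+dr$. Let $\mathbb E_h$ be the expectation tilted by $e^{\gamma'X_n(h)}$, and put $D(y)=X_n(y)-X_n(h)$. Multiplying and dividing by $\int e^{\gamma'X_n}$ gives
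$$z_n(k)=e^{k^2\beta^2n}\int_0^1\mathbb E_h\bigg[\frac{(\int e^{\gamma D}dy)^k}{\int e^{\gamma'D}dy}\bigg]dh.\tag{6.4}$$

Under $\mathbb E_h$ we have $X_n(h)-X_{n-l}(h)=\gamma'l+B_l$, with $B$ a standard Brownian motion. Write $|y-h|=e^{-\tau}$ and $l(y)=(n-\tau)_+$. Given $B$, the field $D$ is Gaussian. Its conditional variance at $y$ is at most $l(y)+2$, and its conditional mean is
$$-\int_0^n\min(1,e^{r-\tau})\,dX_r(h)=-\int(\gamma'l+B_l)\,d\rho_y(l).$$
Here $\rho_y$ is the measure on $[0,n]$ with $\rho_y([l,n])=\min(1,e^{n-\tau-l})$. If $\tau\le n$, it is a probability measure on $[l(y),n]$.

Put $\delta=\gamma'/2-1/\gamma'\ge0$. For a large constant $C$, let $\mathcal B$ be the event
$$l^{1/4}-C\le B_l+\delta l\le C(1+l)\qquad(0\le l\le n).$$
Note that $\gamma'(\gamma'-\delta)=\gamma'^2/2+1$. So on $\mathcal B$,
$$\mathbb E_h[e^{\gamma'D(y)}\mid B]\ll\exp\big(-l(y)-l(y)^{1/4}\big).$$
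Thus the denominator in (6.4) has conditional mean $O(e^{-n})$.

Still on $\mathcal B$, the average of $D$ over $\{y\in[0,1]:|y-h|\le e^{-n}\}$ has conditional mean bounded below and conditional variance at most $2$. By the inequalities of Jensen, Chebyshev and Markov, the quotient in (6.4) is $\gg e^{(1-k)n}$ with conditional probability at least $1/2$. Hence
$$z_n(k)\gg e^{(k^2\beta^2-k+1)n}\,\mathbb P(\mathcal B).$$

If $k\beta>1$, then $\delta>0$ and $\mathbb P(\mathcal B)\gg1$.

If $k\beta=1$, let $Q$ be a three-dimensional Bessel process started at $1$. The law of $1+B$ on paths that stay positive up to time $n$ has density $1/Q_n$ with respect to the law of $Q$. Almost surely, $l^{1/4}-C'\le Q_l-1\le C'(1+l)$ for all $l$, with a finite random $C'$. Also $Q_n/\sqrt n$ is tight. So $\mathbb P(\mathcal B)\gg n^{-1/2}$ for large $C$.

This completes the proof that $z_n(k)\asymp\Phi_T(k,\beta)$.

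### 6.4 Conclusion

Apply Theorem 1 with $b=2\beta$ and $\mu$ equal to Lebesgue measure on $[0,1]$. This proves Theorem 2, except for the unconditional upper bound when $\beta\ge2$ and $k\beta<2$.

For that range we use Heath-Brown's inequality [I, Lemma 7.1]. For $t\asymp T$ it states that
$$|\zeta(\tfrac12+it)|^3\ll\log T\Big(1+\int_{|v|\le2\log^2T}|\zeta(\tfrac12+it+iv)|^3e^{-|v|}dv\Big).$$
Bounding $|\zeta|^{2\beta-3}$ by its maximum on $[t,t+1]$ gives
$$\int_0^1|\zeta(\tfrac12+it+ih)|^{2\beta}dh\ll(\log T)^{2\beta/3-1}\Big(1+\sum_{|l|\le3\log^2T}e^{-|l|}\int_l^{l+1}|\zeta(\tfrac12+it+iv)|^3dv\Big)^{2\beta/3}.$$

Put $k'=2k\beta/3<4/3$. The pair $(k',3/2)$ is already covered unconditionally. Applying its bound at heights $T/2$, $T$ and $2T$ gives
$$\mathrm{MoM}_T(k,\beta)\ll(\log T)^{k'-k}\,\Phi_T(k',3/2)=\Phi_T(k,\beta).$$
The last identity holds in each of the cases (iii), (v) and (vi). ∎
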